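\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\QH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SI}{\Sigma}
\newcommand{\sma}{\wedge}
\newcommand{\iso}{\cong}
\newcommand{\mf}[1]{\underline{#1}}
\newcommand{\ulZ}{\underline{\Z}}
\newcommand{\MUG}[1]{MU^{(\!(#1)\!)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainres}{Main Result}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}

\title{The quaternionic slices of periodic Real bordism}
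\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 55P91, 55N22; Secondary 55N91, 55Q91}

\begin{document}

\begin{abstract}
We determine all slices of the norm of Real bordism to the quaternion group $Q_8$ after inverting one class, and we prove a Gap Theorem for this spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The slice filtration of Hill, Hopkins, and Ravenel \cite{HHR}, which extends a filtration of Dugger \cite{D}, owes its main applications to two theorems. Both concern the norm $\MUG{G}=N_{C_2}^G MU_{\mathbb R}$ of Real bordism to a cyclic $2$-group $G$. The Slice Theorem says that each slice is the smash product of $H\ulZ$ with a wedge of cells $G_+\sma_H S^{k\rho_H}$ with $H\neq e$. The Gap Theorem says that $\pi_j^G$ vanishes for $-4<j<0$, even after inverting a class whose degree is a multiple of the regular representation.

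The only noncyclic finite $p$-group in a small Morava stabilizer group is $Q_8$, and one would like such theorems for it. Guillou and Yarnall \cite{GY} computed the slices of $\SI^nH\mf{\F}_2$ over its Klein four quotient. Later computations \cite{S,GS,GK}, for the Klein four group and for $Q_8$, also concern suspensions of Eilenberg-Mac~Lane spectra. The problem for the quaternionic norm is raised in \cite{MSZ2} and motivates \cite{GKM}. The authors of \cite{DKLLW}, who compute the $Q_8$-homotopy fixed points of Lubin-Tate theory at height two by other methods, point to the missing slice information as the obstacle to the approach used for cyclic groups.

We prove both theorems for a periodic form of the quaternionic norm. Everything is localized at $2$, and we use the {\bf regular} slice filtration \cite{U}.

\begin{defn}
Let $G=Q_8$, with regular representation $\rho$, and let $X=\MUG{G}$. Let $t$ be the image in the underlying group $\pi_2^uX$ of the first generator $r_1$ of \cite{HHR} for the subgroup $\langle i\rangle$. Let $D=N(t)\in\pi_\rho^GX$ be its norm, and set
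\[ \Omega=D^{-1}X. \]
\end{defn}

The Real orientation of \cite{HS} extends to a $G$-map from $\Omega$ to height two Lubin-Tate theory. Since $\SI^\rho\Omega\simeq\Omega$, we have $P^{n+8}_{n+8}\Omega\simeq \SI^\rho P^n_n\Omega$, so eight slices determine the rest. Write $\QH$ for the four-dimensional irreducible representation of $G$.

\begin{mainres}
The odd slices of $\Omega$ are trivial, and
\begin{align*}
P^0_0\Omega&\simeq (H\ulZ\sma S_0)\vee\textstyle\bigvee_{\mathcal B} H\mf{B},\\
P^2_2\Omega&\simeq (H\ulZ\sma S_2)\vee\textstyle\bigvee_{\mathcal B}\tau_{\geq1}\SI^{\QH-2}H\mf{\cH},\\
P^4_4\Omega&\simeq (H\ulZ\sma S_4)\vee\textstyle\bigvee_{\mathcal B}\SI^{\QH}H(\mf{J}\oplus\mf{J}),\\
P^6_6\Omega&\simeq H\ulZ\sma S_6 .
\end{align*}
Here $S_n$ is a wedge of countably infinitely many copies of each cell $G_+\sma_HS^{k\rho_H}$ with $|H|\in\{2,4\}$ and $k|H|=n$. The Mackey functors $\mf B$, $\mf\cH$, and $\mf J$ are given in Section~\ref{sec:players}, and $\mathcal B$ is a basis of the $\F_4$-algebra $\Lambda_0$ of Proposition~\ref{Stable}. Moreover,
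\[ \pi_{-1}^G\Omega=0,\qquad \pi_{-2}^G\Omega=0,\qquad \pi_{-3}^G\Omega\neq0.\]
\end{mainres}

These are Theorems~\ref{EvenSlices}, \ref{ZeroSlice}, and \ref{Gap}. The gap is narrower than for cyclic groups, but it contains the degree $-2$ used in \cite{HHR}. It extends to all generalized quaternion groups (Corollary~\ref{GenQuat}). Unlike the cyclic gap, it requires a localization, since $\pi^G_{-1}\SI^{-\rho}X\neq0$ (Proposition~\ref{NoGap}). We also find every differential in the slice spectral sequence for the geometric fixed points of $\Omega$ (Theorem~\ref{Diffs}).

Inverting $D$ discards the $Q_8$-actions on formal groups of height greater than two. We do not determine the slices of $X$ itself, or of Lubin-Tate theory at heights $6,10,\dots$.

The proof has an algebraic half and a topological half. The underlying homotopy of $X$ is not a signed permutation module; already $\pi_2^uX$ is the lattice of Hurwitz quaternions. We show that after inverting $D$ the action is linear in the \'etale topology near its fixed points. We then recover the slices from their restrictions to proper subgroups, a point of view developed in \cite{Wi}. The necessary differentials are forced by the vanishing of $\pi_1MO$, as in the Reduction Theorem of \cite{HHR} and the vanishing lines of \cite{DLS}.

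Section~\ref{sec:background} contains background, and Section~\ref{sec:C4} recalls the cyclic case. The new lattices and Mackey functors appear in Section~\ref{sec:Mackey}, and the algebraic half of the proof is Section~\ref{sec:under}. We identify the slices in Section~\ref{sec:slices}, prove the Gap Theorem in Section~\ref{sec:gap}, and compute differentials in Section~\ref{sec:SS}.

\section{Background}\label{sec:background}

\subsection{$Q_8$-representations}
Let $Z=\{\pm1\}$ and $K=G/Z$. The subgroups of order four are $C_i$, $C_j$, and $C_k$, and $C$ denotes any one of them. They are the kernels of the sign representations $\alpha$, $\beta$, and $\gamma$, respectively. We have
\[\rho=1+\alpha+\beta+\gamma+\QH,\qquad \rho_C=1+\sigma+\lambda,\]
and $\QH$ restricts to $2\lambda$. We write $\Z$ for $\Z_{(2)}$ and $W=\Z[\omega]$, where $\omega^2+\omega+1=0$. Thus $W/2=\F_4$.

\subsection{The slice filtration}
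Write $P_nY$ for the fiber of $Y\to P^{n-1}Y$. This filtration is multiplicative, and it is compatible with restriction, filtered colimits, and suspension by $\rho$ \cite{HHR,U}. By \cite{HY}, we have $Y\geq n$ if and only if $\Phi^HY$ is $\lceil n/|H|\rceil$-connective for every $H$.

Let $\cP$ be the family of proper subgroups of $G$, and set
\[ \widehat Y=F(E\cP_+,Y),\qquad TY=\Phi^G\widehat Y.\]
The functor $T$ is exact and lax symmetric monoidal. It depends only on $E\cP_+\sma Y$, and it vanishes on spectra induced from proper subgroups. Since $E\cP$ has finite type, $T$ commutes with wedges that are uniformly bounded above. We take $E\cP$ to be inflated from $K$. Then $\Phi^GY$ and $TY$ are computed by the same formulas from the $K$-spectrum $Y^Z$ (compare \cite[Section 3.3]{GS}).

\begin{lem}\label{Cover}
If $Y\simeq\widehat Y$, then $\Phi^GP_nY\to TP_nY$ is the $\lceil n/8\rceil$-connective cover.
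\end{lem}

\begin{proof}
The cofiber of $\widehat{P_nY}\to Y$ is $\widehat{P^{n-1}Y}$, which is $<n$. The spectrum concentrated over $G$ with geometric fixed points $\tau_{<\lceil n/8\rceil}TP_nY$ is also $<n$. The fiber of the map from $\widehat{P_nY}$ to this spectrum is $\geq n$, so that fiber is $P_nY$.
\end{proof}

\subsection{Review of the Klein four group}
Let $\ulZ^*$ be the Mackey functor with value $\Z$ everywhere and identity transfers. The following facts are known \cite{HK,Kr,S}; we recall the arguments.

\begin{prop}\label{Klein}\
\begin{enumerate}
\item $\pi_*\Phi^GH\ulZ=\F_2[y_\alpha,y_\beta,y_\gamma]/(y_\alpha+y_\beta+y_\gamma)$, with generators in degree $1$. The orientation class $u_{2\beta}$ maps to $y_\alpha y_\gamma$, and similarly for $\alpha$ and $\gamma$.
\item $H_K\ulZ^*\simeq\SI^{3-\alpha-\beta-\gamma}H_K\ulZ$.
\item $\pi_j\Phi^GH\ulZ\to\pi_jTH\ulZ$ is an isomorphism for $j\geq-2$, and $\pi_{-3}TH\ulZ=\F_2$.
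\end{enumerate}
\end{prop}

\begin{proof}
Holler and Kriz show that
\[\pi_*\Phi^KH\mf\F_2=\F_2[x_\alpha,x_\beta,x_\gamma]/(x_\alpha x_\beta+x_\beta x_\gamma+x_\gamma x_\alpha).\]
The generators are inflated from $C_2$, have degree $1$, and have Bockstein $1$. Since $2=0$ in $\pi_*\Phi^KH\ulZ$, this ring is the kernel of the Bockstein. Put $y_\alpha=x_\beta+x_\gamma$, and so on. The relation becomes $x_\beta^2=y_\alpha y_\gamma$, which gives (1).

Statement (2) holds because the quotient of the unit sphere in $\alpha+\beta+\gamma$ by any subgroup of $K$ is a $2$-sphere. It gives
$\widetilde H_*(\widetilde{E\cP}/K;\Z)=\pi_*\Phi^KH\ulZ^*=\pi_{*-3}\Phi^KH\ulZ$.
The fiber of the map in (3) has $\pi_{-j}=\widetilde H^j(\widetilde{E\cP}/K;\Z)$. This is therefore zero for $j\leq3$ and $\F_2$ for $j=4$.
\end{proof}

\section{Review of $C_4$}\label{sec:C4}

Write $A_n=\pi_{2n}^uX$ and $R=A[D^{-1}]$, so that $R_n=\pi^u_{2n}\Omega$. The element $-1$ acts on $A_n$ by $(-1)^n$. Each $x\in A_d$ lifts uniquely to $\pi^Z_{d\rho_Z}X$ and so has a norm $N(x)\in\pi^G_{d\rho}X$. Recall that $\Phi^GX\simeq MO$.

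\begin{defn}
A $G$-spectrum $Y$ is {\bf locally pure} of dimension $n$ if its restriction to each proper subgroup $H\neq e$ is a wedge of spectra $H_+\sma_{H'}S^{k\rho_{H'}}\sma H\ulZ$ with $H'\neq e$ and $k|H'|=n$. Its {\bf lattice} is the $G$-module $\pi_n^uY$.
\end{defn}

The restriction of $X$ to $C$ is $\MUG{C}\sma\MUG{C}$, which is the smash product of $\MUG C$ with a wedge of cells of the above kind. So the results of \cite{HHR} apply to it.

\begin{thm}[\cite{HHR}]\label{HHRThm}\
\begin{enumerate}
\item The even slices of $X$ are locally pure, and the odd slices are trivial on proper subgroups. The ring $A$ has polynomial generators that $C/Z$ permutes freely up to sign.
\item If $Y$ is locally pure of negative dimension, then $\pi_j^HY=0$ for $j\geq-3$ and $H=Z$ or $C$.
\item The $C_i$-slice spectral sequence of $X$ has $d_5(u_{2\sigma})=a_\sigma^3a_\lambda N_Z^{C_i}(t)$.
\end{enumerate}
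\end{thm}

These are the Slice Theorem, the Cell Lemma, and the Slice Differentials Theorem. All isotropy groups of $E\cP$ contain $Z$, so (2) gives
\begin{equation}\label{Negative}
\pi_j^G\widehat{P^{-1}Y}=0\qquad\text{for $j\geq-3$, when $Y=\SI^{d\rho}X$ or $Y=\Omega$.}
\end{equation}

\begin{lem}\label{Rigid}
If $Y$ and $Y'$ are locally pure of dimension $n$, then
\[ [E\cP_+\sma Y,Y']^G\iso\Hom_G(\pi_n^uY,\pi^u_nY').\]
\end{lem}

\begin{proof}
For proper $H$, the space of $H$-maps $Y\to Y'$ is discrete, as both are $n$-slices. It equals $\Hom_H(\pi^u_nY,\pi_n^uY')$, because the double coset formula reduces this claim to $\pi_0^{H'}H\ulZ=\Z$. Now take the limit over the orbit category of $\cP$.
\end{proof}

So $\pi_*TY$ is a functor of the lattice. It kills every map that is a transfer from $C$, since such a map factors through $G/C_+\sma Y$.

\section{Lattices and Mackey functors for $Q_8$}\label{sec:Mackey}

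\subsection{Lattices}
For $\Z G$-modules $Q$ and $M$, let $\{Q,M\}$ be the quotient of $\Hom_G(Q,M)$ by the transfers from proper subgroups. These are the morphisms of a triangulated category, in which every short exact sequence that splits over each $C$ gives a triangle \cite{CPW}. Lattices of finite rank are compact in it. We call a lattice {\bf free} if it is induced from a sum of copies of one character of $Z$. A lattice of finite rank on which $-1$ acts by a scalar is free exactly when its reduction modulo $2$ is a free $K$-module.

\begin{eg}
Let $I$ be the augmentation ideal of $\Z[K]$. The lattice $I\otimes I^*$ is the sum of $\Z$ and a free lattice, so $\{I,I\}=\{\Z,\Z\}=\F_2$.
\end{eg}

\begin{eg}\label{Hurwitz}
Let $\cH$ be the Hurwitz order, with $G$ acting on the left. Right multiplication by an element of order three splits $\cH\otimes W$ as $V\oplus\overline V$. Each summand is isomorphic to $\cH$ over $\Z G$. The reduction $V/2$ has a basis $x,y$ with
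\[ gx=x,\qquad gy=y+c(g)x,\]
where $c\colon K\to\F_4$ is an additive isomorphism. For $\overline V$, we replace $c$ by its conjugate.

The rank varieties of $V/2$ and $\overline V/2$ are distinct lines. Hence $V\otimes_W\overline V$ and $\Hom_W(\overline V,V)$ are free. The maximal ideal of $\Hom_G(\cH,\cH)=\cH^{op}$ has a generator that exchanges $V$ and $\overline V$, so this ideal consists of transfers from $Z$. The identity is not a transfer, since $\cH/2$ is free over each $C/Z$ but not over $K$. Thus $\{\cH,\cH\}=\F_4$.
\end{eg}

\begin{lem}\label{SymV}
Let $y$ generate $V$. As a module over $G$ and $W[N(y)]$, the algebra $\Sym V$ is the sum of
$W[N(y)]\otimes(W\oplus V\oplus\Sym^2V)$
and a module that is free in each degree. Also $\Sym^2V\iso I\otimes W$.
\end{lem}

\begin{proof}
Modulo $2$ we have $N(y)=y^4+x^3y$. For $n\geq3$, the quotient of $\Sym^nV$ by $N(y)\Sym^{n-4}V$ is therefore a lattice whose reduction is $x^{n-3}\Sym^3(V/2)$. It is free, because $\sum_{c\in\F_4}(y+cx)^3=x^3$. So it splits off.

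The module $\Sym^2(V/2)$ has socle $\F_4x^2$. Hence the dual of $\Sym^2V$ is a quotient of $W[K]$. It has rank three and no invariants, so it is $I^*\otimes W$.
\end{proof}

\subsection{Three new slices}\label{sec:players}

\begin{eg}
The Mackey functor $\mf B$ is constant at $W$ on proper subgroups. Its top two levels are
\[\xymatrix@C=5em{
 & W\oplus\F_4 & \\
 W\ar[ur]^{(2a,\,\bar a)} & W\ar[u]|{(2a,\,\omega\bar a)} & W.\ar[ul]_{(2a,\,\omega^2\bar a)}
}\]
The arrows give the transfers of $a$. Each restriction is the projection to $W$, and all Weyl actions are trivial. Like every Eilenberg-Mac~Lane spectrum, $H\mf B$ is a $0$-slice.
\end{eg}

\begin{eg}
The Mackey functor $\mf\cH$ has value $H_0(H;\cH)$ at $H$, with the projections as transfers. Let $Y_2$ be the Postnikov cover $\tau_{\geq1}\SI^{\QH-2}H\mf\cH$.
\end{eg}

\begin{eg}
The Mackey functor $\mf J$ is the kernel of the surjection $\uparrow_Z^G\downarrow^G_Z\ulZ^*\to\ulZ^*$. Its values at $G$, $C$, $Z$, and $e$ are $0$, $\Z$, $I$, and $I$. Let $Y_4=\SI^\QH H\mf J$.
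\end{eg}

\begin{prop}\label{Cells}
The spectra $Y_2$ and $Y_4$ are locally pure of dimensions $2$ and $4$, with lattices $\cH$ and $I$. For both, $\Phi^GY_n\to TY_n$ is the $1$-connective cover. Every group $\pi_jTY_2$ has dimension one over $\{\cH,\cH\}=\F_4$, and $TY_4\simeq\SI^2TH\ulZ$.
\end{prop}

\begin{proof}
Over $C$, the lattice $\cH$ is induced from two copies of the sign lattice of $Z$. The coinvariant Mackey functor of the sign lattice has Eilenberg-Mac~Lane spectrum $\SI^{3-3\sigma}H_Z\ulZ$, as one sees from the cohomology of $S^{3\sigma}/Z=\SI\mathbb{RP}^2$. Suspending by $4\sigma-2$ gives $\SI^{\rho_Z}H\ulZ$. So $\SI^{\QH-2}H\mf\cH$ is locally pure.

The $Z$-fixed points of $H\mf\cH$ are given by the coinvariant Mackey functor of the $K$-module $M=\cH/2$. This module is free over each $C/Z$. Hence
\[ TH\mf\cH\simeq (HM)^{tK},\qquad \Phi^GH\mf\cH\simeq\mathrm{cofib}\big((HM)_{hK}\to H(M_K)\big)\simeq\tau_{\geq2}(HM)^{tK}.\]
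Over $\F_4$ we have $M\iso\F_4[K]/(\delta)$, for an element $\delta$ whose annihilator is $(\delta)$. The resulting periodic resolution shows that each Tate group is $\F_4$. It follows that $\SI^{\QH-2}H\mf\cH$ is connective, with $\mf\pi_0$ concentrated at $G$. The claims about $Y_2$ follow.

Let $E$ be the cofiber of $G/Z_+\to S^0$, so that $Y_4=\SI^{\QH-1}E\sma H\ulZ^*$. Over $C$ we have $H\ulZ^*\simeq\SI^{2-\lambda}H\ulZ$ and $E\simeq S^\sigma\vee\SI (C/Z_+)$. Thus $Y_4$ is locally pure. Since $\Phi^G$ and $T$ kill induced spectra, the remaining claims follow from Proposition~\ref{Klein}.
\end{proof}

\section{The underlying homotopy of $\Omega$}\label{sec:under}

The ring $A$ classifies a formal group with strictly isomorphic coordinates $x_g$, for $g\in G$, such that $x_{-g}=-x_g\circ[-1]$. The group $G$ permutes the coordinates.

The homology of $X$ is polynomial on the conjugates of the coefficients $m_n$ of the logarithm. Modulo decomposables, $A_n$ is spanned by the differences $m_n-gm_n$ for $g=i,j,k$, together with $2m_n$ if $n+1$ is a power of $2$ and $m_n$ otherwise. The Lipschitz quaternions with even coordinate sum form the lattice $\cH(1+i)$. So the indecomposables are
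\begin{equation}\label{Indec}
QA_n\iso\begin{cases}\cH&\text{if $n+1$ is a power of $2$,}\\ \text{free of rank four}&\text{otherwise.}\end{cases}
\end{equation}
The class $t=m_1-im_1$ generates $A_1\iso\cH$.

By a {\bf fixed point} we mean a $G$-invariant ring map $p\colon R\to\kappa$ to an algebraically closed field of characteristic $2$. This is a formal group law $F$ with an action of $G$ by strict automorphisms $\phi_g$, such that $\phi_{-1}=[-1]$ and $\phi_i(x)=x+tx^2+\cdots$ with $t\neq0$. Since $(\phi_i-1)^2=-2\phi_i$, the last condition says that $F$ has height two. Fixed points exist, because the endomorphism ring at height two contains $\cH$.

\subsection{Linearization}

Write $W[G\cdot e_n]$ for the symmetric algebra on a free $W$-lattice of rank four in degree $n$, with generator $e_n$.

\begin{prop}\label{Linear}
Let $p$ be a fixed point, and choose $\F_4\subset\kappa$. After possibly exchanging $V$ and $\overline V$, there is a graded equivariant map
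\[ R'=\Sym V\otimes W[G\cdot e_2,G\cdot e_3,\dots]\longrightarrow R\otimes W\]
that induces an isomorphism on strict henselizations at $p$.
\end{prop}

\begin{proof}
Let $A(n)$ be the subring of $A$ generated in degrees at most $n$. It is polynomial on $4n$ generators, and it classifies the same data as $A$ modulo degree $n+2$. Let $E_n$ be the cotangent space of $A(n)\otimes\kappa$ at $p$. This is a $K$-module of dimension $4n$, and $E_n/E_{n-1}=QA_n\otimes\kappa$. Put $\nu=\sum_{g\in K}g$. The dimension of $\nu E_n$ is the rank of a maximal free summand of $E_n$.

We first compute this dimension. Varying the coordinates $x_1,x_i,x_j,x_k$ to first order, with the formal group held fixed, gives a $K$-map $U_n\to E_n^*$. Here $U_n$ is free of rank $n$, since $K$ permutes its four summands freely. The kernel consists of the infinitesimal strict automorphisms of $F$ modulo degree $n+2$. These are the series $\psi\in x^2\kappa[x]/(x^{n+2})$ with $\psi(F(x,y))\equiv\psi(x)+\psi(y)$, and $G$ acts on them by composition with the $\phi_g$.

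A nonzero $\psi$ has leading term $ax^{2^s}$ for some $s$. If $\psi$ is invariant, then
\[ 0=\psi\circ(\phi_i-_F1)=at^{2^s}x^{2^{s+1}}+\cdots,\]
so $2^s\leq n+1<2^{s+1}$. This determines $s$, so the invariants of the kernel have dimension at most one. Hence the image of $\nu U_n$ in $E_n^*$ has dimension at least $n-1$. Dually, so does the image of $\nu E_n$ in $U_n^*$.

Suppose that a nonzero element of $\nu E_n$ vanished on $U_n$. It would vanish on $U_m$ for all $m\geq n$, so each such $E_m$ would be free. Then $QA_m\otimes\kappa$ would be free for all $m>n$, contrary to \eqref{Indec}. Now let $v\in A_1/2$ be the coefficient of $xy$ in the formal group law. It is nonzero and independent of the coordinate. So $dv$ is a nonzero invariant of $E_1$ that vanishes on every $U_n$. It follows that $dv\notin\nu E_n$. Therefore $E_n$ is not free, and
\[\dim\nu E_n=n-1.\]

We now choose generators. The element $dv$ lies in the socle of $E_1=(V\oplus\overline V)\otimes_W\kappa$. So one of the two summands, say $V$, has a socle that lies in no $\nu E_n$. For $n\geq2$, choose $e_n\in A_n\otimes W$ with $\nu\, de_n\notin\nu E_{n-1}$, as follows. If $QA_n$ is free, let $e_n$ lift a generator. Otherwise $E_n$ is generated over $E_{n-1}$ by lifts of generators of the two summands of $QA_n\otimes W$. Since $\nu E_n\neq\nu E_{n-1}$, one of these two lifts will do.

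These choices define the map from $R'$. The induced map
\[(V\otimes_W\kappa)\oplus\kappa[K]^{n-1}\longrightarrow E_n\]
is injective, because it is injective on the socle. Suppose that $n\geq3$ and that $n+1$ is a power of $2$. The subring $A'(n)$ generated by $A(n-1)\otimes W$ and the conjugates of $e_n$ is polynomial on $4n-2$ generators. So is $\Sym V\otimes W[G\cdot e_2,\dots,G\cdot e_n]$. The map between these rings is injective on cotangent spaces at $p$, and so it is \'etale at $p$. The rings $A'(n)$ exhaust $A\otimes W$, and we pass to the colimit.
\end{proof}

\subsection{The lattices $R_n$}

Let $\Lambda=\{\Z,R\}$ be the ring of invariants modulo transfers. Let $\cO=R/(2,\,gr-r)$ be the ring of functions on the scheme of fixed points. Put
\[L_0=\Z,\qquad L_1=\cH,\qquad L_2=I,\qquad L_3=0.\]

\begin{prop}\label{Stable}\
\begin{enumerate}
\item The norm induces an isomorphism $\cO\to\Lambda$ that multiplies degrees by four. In particular, $\Lambda=\Lambda_0[D^{\pm1}]$, and $\Lambda_0$ is spanned by the classes $D^{-d}N(x)$ with $x\in A_d$. Its dimension is countably infinite.
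\item The $\Lambda_0$-module $\{\cH,R_1\}$ is free on the inclusion of $A_1$, and the $\Lambda_0$-module $\{I,R_2\}$ is invertible.
\item For $0\leq r\leq3$ and every lattice $Q$ of finite rank, composition is an isomorphism
\[\{L_r,R_r\}\otimes_{\{L_r,L_r\}}\{Q,L_r\}\longrightarrow\{Q,R_r\}.\]
\end{enumerate}
\end{prop}

By (2), precomposition with $\{\cH,\cH\}$ makes $\Lambda_0$ an $\F_4$-algebra.

\begin{proof}
The $R^G$-module $\{Q,R\}$ commutes with flat base change, so we may work over the strict henselizations of $R^G$. Over such a ring, $R$ becomes a product of strictly henselian rings that $G$ permutes transitively. If there are several factors, or if $2$ is invertible, then $\{Q,R\}$ and $\cO$ become zero. Otherwise we are at a fixed point, and Proposition~\ref{Linear} lets us replace $R$ by $R'$.

A monomial in the conjugates of the $e_n$ is either a monomial in their norms, or its orbit spans a lattice induced from a proper subgroup. With Lemma~\ref{SymV}, this gives
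\[\{Q,R'\}=\F_4[N(y),N(e_2),N(e_3),\dots]\otimes_{\F_4}\{Q,\,W\oplus V\oplus\Sym^2V\}.\]
The lattices $V$ and $\Sym^2V$ have no invariants. So for $R'$, the ring $\cO$ is $\F_4[y,e_2,\dots]$, and the natural map $\Lambda\to\cO$ is the inclusion of the fourth powers. Both reducedness of $\cO$ and this description of $\Lambda$ persist under \'etale base change. So they hold for $R$. This proves (1), since $N(x)$ maps to $x^4$ and $\cO$ has infinite transcendence degree at a fixed point.

The displayed formula respects degrees modulo four. Over $\Z G$, the lattices $W$, $V$, and $\Sym^2V$ are $L_0^2$, $L_1$, and $L_2^2$. This proves (3), and it shows that the modules in (2) are locally free of rank one. The inclusion of $A_1$ is a local generator, because its component in $V$ is one and all $W$-linear $G$-maps $\overline V\to V$ are transfers.
\end{proof}

\begin{thm}\label{Lattices}
The even slices of $\Omega$ are locally pure. For $0\leq r\leq 3$, the lattice $R_r$ is the sum of $\pi^u_{2r}(H\ulZ\sma S_{2r})$ and of copies of $L_r$, indexed by a basis of $\{L_r,R_r\}$ over $\{L_r,L_r\}$.
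\end{thm}

\begin{proof}
We claim that $D\colon A_n\to A_{n+4}$ splits over $C$. Its cokernel is torsion-free, since $A/2$ is a domain. This suffices for odd $n$, where the lattices are modules over the discrete valuation ring $\Z[i]$. For even $n$, they are permutation lattices for $C/Z$ up to a common sign twist. With this twist, the groups $\widehat H^0(C/Z;A_n)$ form a polynomial ring by Theorem~\ref{HHRThm}. The class $D$ is nonzero in this ring, as it is nonzero at a fixed point. So the cokernel has $\widehat H^{-1}=0$ and is a permutation lattice. Extensions of permutation lattices split, and the claim follows. Local purity now passes to the colimit, by the proof of Lemma~\ref{Rigid}.

The claim also shows that $R_r$ is the homotopy colimit of the $A_{r+4s}$ in the triangulated category of Section~\ref{sec:Mackey}. So it lies in the localizing subcategory generated by the lattices of finite rank. By Proposition~\ref{Stable}(3), a basis of $\{L_r,R_r\}$ gives an isomorphism $\bigoplus L_r\to R_r$ in this category. Therefore $R_r$ is a summand of
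\[\textstyle\bigoplus L_r\ \oplus\ \bigoplus_C\uparrow_C^G\downarrow_C^GR_r.\]
This is a sum of copies of $L_r$ and of the lattices of the cells of $S_{2r}$. These have finite rank and local endomorphism rings. By the Krull-Schmidt theorem of \cite{Wa}, any summand of such a sum is a sum of lattices from the same list. The number of copies of $L_r$ is read off from $\{L_r,R_r\}$.

It remains to count the induced summands. The number induced from $Z$ is the rank of $\nu$ on $R_r/2$. For even $r$, the number induced from $C$ is the rank of $1+g$ on the twisted group $\widehat H^0(C/Z;R_r)$, where $g\notin C$. Summed over all degrees, the two images are ideals in rings of invariants. These rings are domains, contain the unit $D$, and are infinite-dimensional in degree zero. The ideals contain the nonzero elements $\nu e_5$ and $(1+g)N_Z^C(e_5)$ of degrees $5$ and $10$, where $e_5\in A_5$ lifts a generator of $QA_5$. So all of these ranks are infinite.
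\end{proof}

\section{The slices of $\Omega$}\label{sec:slices}

Write $T_n=T(P_n\Omega)$ and $T_n^m=T(P_n^m\Omega)$. Multiplication by $D$ gives $\SI T_n\simeq T_{n+8}$. By Theorem~\ref{Lattices}, Lemma~\ref{Rigid}, and Proposition~\ref{Cells}, we have
\begin{equation}\label{ETwo}
\begin{aligned}
\pi_jT_0^0&=\Lambda_0\otimes_{\F_2}\pi_jTH\ulZ, &\qquad \pi_jT_2^2&=\Lambda_0\otimes_{\F_4}\pi_jT(P^2_2X),\\
\pi_jT_4^4&=\{I,R_2\}\otimes_{\F_2}\pi_{j-2}TH\ulZ, & T^6_6&\simeq\ast,
\end{aligned}
\end{equation}
and $T_n^n\simeq\ast$ for odd $n$. In particular,
\begin{equation}\label{Zeros}
\pi_{-1}T^0_0=0,\qquad\pi_0T_4^4=0,\qquad\pi_1T_4^4=0.
\end{equation}
The tower $T_*$ has a multiplicative spectral sequence, in which $d_r$ lowers $j$ by one and raises $n$ by $r-1$. The ring $\Lambda_0$ consists of permanent cycles, by Proposition~\ref{Stable}(1).

\begin{lem}\label{Nilp}
We have $\Omega\simeq\widehat\Omega$, and every map $\pi_*T_{n+8}\to\pi_*T_n$ is zero.
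\end{lem}

\begin{proof}
The spectra $\Phi^G\Omega$, $T\Omega$, and $T_n$ are modules over $\Phi^GX=MO$. The class $\Phi^GD$ lies in $\pi_1MO=0$. It acts invertibly on the first two, which are therefore trivial. The composite $\SI T_n\simeq T_{n+8}\to T_n$ is multiplication by the same class.
\end{proof}

\subsection{The first differential}

Let $C=C_i$, and let $p$ be a fixed point. There is a lax monoidal map $TY\to(\Phi^CY)^{t(G/C)}$. The spectrum $\Phi^CP^{4s}_{4s}\Omega$ is $s$-connective. Its bottom homotopy group is the twisted group $\widehat H^0(C/Z;R_{2s})$, which $p$ maps invariantly to $\kappa$. We obtain multiplicative maps
\begin{equation}\label{Chi}
\chi_p\colon\pi_jT^{4s}_{4s}\longrightarrow\pi_j(\Phi^CP^{4s}_{4s}\Omega)^{t(G/C)}\longrightarrow\widehat H^{s-j}(G/C;\kappa)
\end{equation}
to a graded field. We also write $\chi_p$ for the second map alone.

\begin{lem}\label{DThree}
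In the spectral sequence for $X$, the map $d_3\colon\pi_1TH\ulZ\to\pi_0T(P_2^2X)$ is an isomorphism, and $d_3(u_{2\beta})\neq0$. For $\Omega$, the map $d_3\colon\pi_{j+1}T_0^0\to\pi_jT^2_2$ is onto for $j=0,1$.
\end{lem}

\begin{proof}
We have $\Phi^CP^2_2\Omega\simeq\ast$, so the first differential of the tower $(\Phi^CP_*\Omega)^{t(G/C)}$ is $d_5$. The image of $u_{2\beta}$ comes from $\pi_2(\Phi^CP^0_0\Omega)^{h(G/C)}$. Hence its $d_5$ comes from $\pi_1(\Phi^CP^4_4\Omega)^{h(G/C)}$. By Theorem~\ref{HHRThm}(3), the underlying class is $N_Z^C(t)$. So in this tower,
\begin{equation}\label{DFive}
\chi_p(d_5u_{2\beta})=p(t)^2\neq0.
\end{equation}
If $d_3(u_{2\beta})$ were zero, then $u_{2\beta}$ would lift to $\pi_2T_0^4$, since $\pi_1T^4_4=0$. This contradicts \eqref{DFive}. So $d_3(u_{2\beta})\neq0$ for $\Omega$, and hence for $X$.

Since $u_{2\beta}=y_\alpha y_\gamma$, the Leibniz rule shows that $d_3$ is nonzero on $\pi_1TH\ulZ$. An automorphism of $G$ of order three preserves $X$ and permutes $y_\alpha,y_\beta,y_\gamma$ cyclically. So $d_3$ is injective on this group, and its source and target both have order four. The last claim follows from \eqref{ETwo} and $\Lambda_0$-linearity.
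\end{proof}

\begin{prop}\label{Key}
We have $\pi_0T_4=\pi_0T_6=\pi_0T_8=0$, and $\pi_0T_2\to\pi_0T_2^2$ is an isomorphism.
\end{prop}

\begin{proof}
By \eqref{ETwo} and \eqref{Zeros}, the three groups are isomorphic, and $\pi_0T_{10}$ maps onto them. By Lemma~\ref{Nilp}, the map $\pi_0T_4\to\pi_0T_2$ is then zero. Consider the exact sequence
\[\pi_1T_2\longrightarrow\pi_1T^2_2\longrightarrow\pi_0T_4\longrightarrow\pi_0T_2\longrightarrow\pi_0T^2_2.\]
The first and last maps are onto by Lemma~\ref{DThree}, since $d_3$ factors through them. The result follows.
\end{proof}

\subsection{The slices in dimensions not divisible by $8$}

\begin{thm}\label{EvenSlices}
The odd slices of $\Omega$ are trivial, and the slices in dimensions $2$, $4$, and $6$ are as stated in the Main Result.
\end{thm}

\begin{proof}
By Lemmas~\ref{Cover} and \ref{Nilp}, we have $\Phi^GP_n\Omega\simeq\tau_{\geq1}T_n$ for $1\leq n\leq8$. For odd $n$ we have $T_{n+1}\simeq T_n$. So $P^n_n\Omega$ has trivial geometric fixed points for every subgroup.

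Let $n$ be $2$, $4$, or $6$. Since $\pi_0T_{n+1}=0$, the cofiber sequence $T_{n+1}\to T_n\to T_n^n$ remains one after applying $\tau_{\geq1}$. So $\Phi^GP_n^n\Omega\to T^n_n$ is the $1$-connective cover.

Let $Y$ be the proposed wedge. By Proposition~\ref{Cells}, the map $\Phi^GY\to TY$ is also the $1$-connective cover. By Theorem~\ref{Lattices} and Proposition~\ref{Stable}, the lattice of $Y$ is isomorphic to $R_{n/2}$. So $\widehat Y\simeq\widehat{P_n^n\Omega}$ by Lemma~\ref{Rigid}. Both $Y$ and $P^n_n\Omega$ are therefore the fiber of the map from $\widehat Y$ to the spectrum concentrated over $G$ with geometric fixed points $\tau_{\leq0}TY$.
\end{proof}

\subsection{The $8k$-slices}

\begin{thm}\label{ZeroSlice}
The slice $P_0^0\Omega=H\mf\pi_0\Omega$ is as stated in the Main Result.
\end{thm}

\begin{proof}
We begin with $X$. Let $X'$ be the fiber of $X\to H\ulZ$. It agrees with $P_2X$ on proper subgroups, where it is $1$-connective. Since $\pi_1MO=0$, we get
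\[\ker(\pi_0^GX\to\Z)=\pi_0^GX'\iso\pi_0\Phi^GX'\iso\pi_1\Phi^GH\ulZ.\]
By Lemma~\ref{DThree}, this group maps isomorphically to $\pi_0T(P^2_2X)\iso\F_4$. The cofiber of the unit of $X$ is $1$-connective, so $\pi_0^GX$ is a quotient of the Burnside ring. Since $\pi_0^CX=\Z$, the kernel above is generated by the three classes $\epsilon_C=[G/C]-2$. An automorphism of order three permutes them cyclically, so they are its three nonzero elements.

Now we turn to $\Omega$. By \eqref{Negative} and Lemma~\ref{Nilp}, we have $\pi_0^G\Omega=\pi_0^G\widehat{P_0\Omega}$. The spectrum $E\cP_+\sma P_2\Omega$ is $1$-connective, so $\pi^G_0\widehat{P_2\Omega}=\pi_0T_2$. The $G$-fixed points of $\widehat{P^0_0\Omega}$ are coconnective, with $\pi_0=R_0^G$. Proposition~\ref{Key} therefore gives an exact sequence
\[0\longrightarrow\Lambda_0\otimes_{\F_4}\pi_0T(P^2_2X)\longrightarrow\pi_0^G\Omega\longrightarrow R_0^G\longrightarrow0.\]
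The last map is onto because $R_0^G$ is spanned by transfers and the classes $D^{-d}N(x)$. Thus $\mf\pi_0\Omega$ is an extension of the fixed point Mackey functor of $R_0$ by a copy of $\Lambda_0$ concentrated at $G$.

Decompose $R_0$ as in Theorem~\ref{Lattices}. The induced summands split off $\mf\pi_0\Omega$ by adjunction. What remains is constant at a trivial lattice $M$ on proper subgroups, where $M/2=\Lambda_0$. Its value at $G$ is $s(M)\oplus\Lambda_0$, for any additive section $s$. The transfer of $a\in M$ from $C$ is
\[[G/C]\cdot s(a)=2s(a)+\bar a\,\epsilon_C.\]
Lift the $\F_2$-basis $\mathcal B\cup\omega\mathcal B$ of $M/2$ to a basis of $M$. This is possible because $M$ is free of countable rank: interleave the flags of the two bases and use Nakayama's lemma. The result is one copy of $\mf B$ for each element of $\mathcal B$.
\end{proof}

\section{Homotopy group computations}\label{sec:gap}

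\begin{thm}[Gap Theorem]\label{Gap}
We have $\pi^G_{-1}\Omega=\pi^G_{-2}\Omega=0$, while $\pi^G_{-3}\Omega$ is infinite.
\end{thm}

\begin{proof}
The spectrum $E\cP_+\sma P_0\Omega$ is connective. With \eqref{Negative} and Lemma~\ref{Nilp}, this gives $\pi_j^G\Omega\iso\pi_jT_0$ for $-3\leq j\leq-1$. Proposition~\ref{Key} gives $\pi_{-1}T_0\iso\pi_0T_8=0$. Lemma~\ref{Nilp} gives short exact sequences
\[0\longrightarrow\pi_jT_0\longrightarrow\pi_jT_0^7\longrightarrow\pi_{j-2}T_0\longrightarrow0.\]

Take $j=0$. By \eqref{Zeros} and Lemma~\ref{DThree}, the group $\pi_0T_0^7$ injects into $\pi_0T^0_0=\Lambda_0$. Since $\pi_0T_0$ maps onto $\Lambda_0$, we get $\pi_{-2}T_0=0$.

Taking $j=-1$, we get $\pi_{-3}T_0\iso\pi_{-1}T_0^7$. The groups $\pi_0T^0_0$ and $\pi_0T^2_2$ consist of permanent cycles. So $\pi_{-1}T^7_0$ contains the infinite group $\pi_{-1}T_4^4=\{I,R_2\}$.
\end{proof}

The vanishing passes to every localization of $\Omega$ at classes in degrees $d\rho$, since such a localization is a filtered colimit of copies of $\Omega$.

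\begin{cor}\label{GenQuat}
Let $\Gamma$ be a generalized quaternion $2$-group containing $G$, with $i$ in a cyclic subgroup of index two. Let $\Omega_\Gamma=N_Z^\Gamma(t)^{-1}\MUG\Gamma$. Then $\pi^H_{-1}\Omega_\Gamma=\pi^H_{-2}\Omega_\Gamma=0$ for every nontrivial $H\leq\Gamma$.
\end{cor}

\begin{proof}
For cyclic $H$, this is the Gap Theorem of \cite{HHR}. Every noncyclic $H$ contains $i$, and $N_Z^H(t)$ is invertible in $\Omega_\Gamma$ by the double coset formula.

Suppose that $H\iso Q_8$. As an $\MUG H$-module, $\MUG\Gamma$ is the smash product of $\MUG H$ with a wedge of cells $H_+\sma_{H'}S^{k\rho_{H'}}$ with $H'\neq e$. So $\Omega_\Gamma$ is a filtered colimit of smash products of $\Omega$ with such wedges. The claim follows from Theorem~\ref{Gap} and the cyclic case.

Any larger $H$ contains an element $g$ with $g^2=i$. Then $t=r+gr$, where $r=m_1-gm_1$. Modulo transfers, the norm of $t$ to $\langle g\rangle$ is $N(r)\pm N(r)$, which is itself a transfer. Hence $N_Z^H(t)$ is a sum of transfers from proper subgroups, and so is $1\in\pi_0^H\Omega_\Gamma$. These subgroups may be taken nontrivial. The claim follows by Frobenius reciprocity and induction on $|H|$.
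\end{proof}

\begin{prop}\label{NoGap}
The group $\pi^G_{-1}\SI^{-\rho}X$ is nonzero.
\end{prop}

\begin{proof}
We first identify two lattices, which may be done after tensoring with $W$. By \eqref{Indec}, Example~\ref{Hurwitz}, and Lemma~\ref{SymV}, the lattice $A_2$ is the sum of $I^2$ and a free lattice. Likewise, the decomposables in $A_3$ are the sum of $I\otimes\cH$ and a free lattice.

The map $A_3\to QA_3=\cH$ does not split. Otherwise we would have $\nu E_3=\nu E_2$ in the proof of Proposition~\ref{Linear}. Over the Lipschitz order, Example~\ref{Hurwitz} gives $\Ext^1(\cH,I\otimes\cH)=\F_4$. Its nonzero elements are the pullbacks of $\Z[K]\otimes\cH\to\cH$ along automorphisms of $\cH$. So $A_3$ is free. Thus $\pi_0T(P^4_4X)=0$ and $T(P^6_6X)\simeq\ast$.

Let $Y=P^7X$. Since $d_3$ kills squares, its image in $\pi_1T(P_2^2X)\iso\F_4$ has order two. The quotient supports no differential in the tower of $Y$, so $\pi_1TY\neq0$. On the other hand, $\pi_1\Phi^GY$ is a quotient of $\pi_1MO=0$. So the fiber of $Y\to\widehat Y$, which is concentrated over $G$, has nonzero $\pi_0^G\iso\pi^G_{\rho-1}$. By \eqref{Negative}, this group is $\pi^G_{\rho-1}Y=\pi^G_{\rho-1}X$.
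\end{proof}

\section{The slice spectral sequence}\label{sec:SS}

We finish with the spectral sequence of $\Phi^GP_*\Omega$, which is a localized slice spectral sequence in the sense of \cite{MSZ1}. It is easiest to describe the tower $T_*$ first. Let $f\in\pi_1T_8^8$ be the class of $D$.

\begin{thm}\label{Diffs}
There are a basis $z,w$ of $\F_4\otimes\pi_1\Phi^GH\ulZ$ and classes $\theta\in\pi_0T^2_2$ and $\varphi\in\pi_2T^4_4$ such that $w\theta=0$ and
\[\bigoplus_{j\geq\lfloor n/8\rfloor}\pi_jT^n_n=\Lambda_0[f^{\pm1}]\otimes_{\F_4}\big(\F_4[z,w]\oplus\F_4[z]\,\theta\oplus\F_4[z,w]\,\varphi\big).\]
The differentials are linear over $\Lambda_0[f^{\pm1}]$. Up to units of $\Lambda_0$, the nonzero ones on these classes are, for $a,b\geq0$,
\begin{align*}
d_3(z^aw)&=z^a\theta, & d_5(z^aw^{2b+3})&=z^aw^{2b}\varphi,\\
d_5(z^aw^{2b+1}\varphi)&=fz^{a+1}w^{2b}, & d_9(w^{4b+2})&=fw^{4b}.
\end{align*}
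The spectral sequence of $\Phi^GP_*\Omega$ is obtained by deleting the two basis elements $w$ and $\theta$.
\end{thm}

\begin{proof}
Choose a nonzero $\theta\in\pi_0T(P^2_2X)$. By Lemma~\ref{DThree}, there is a basis with $d_3z=0$ and $d_3w=\theta$. Since $d_3(u_{2\beta})\neq0$, we have $z\theta\neq0$, and the coefficient of $zw$ in $u_{2\beta}$ is nonzero. Adding a multiple of $z$ to $w$, we arrange that $w\theta=0$.

The restrictions of $P^2_2X$ to the subgroups $C$ are induced from $Z$. So $u_{2\alpha}$, $u_{2\beta}$, and $u_{2\gamma}$ act invertibly on $T(P^2_2X)$. Hence $z^a\theta\neq0$ for all $a$, and $w$ is not a multiple of $y_\alpha$. This gives $d_3$.

By \eqref{Zeros}, $d_5z=d_5w^2=0$. Put $\varphi=d_5(w^3)$, and let $p$ be a fixed point. We have $\chi_p(u_{2\alpha})\neq0$, since $u_{2\alpha}$ restricts to $1$ on $C_i$. We have $\chi_p(u_{2\beta})=0$, since this class comes from $\pi_2(H\kappa)^{h(G/C_i)}$. So $y_\alpha$ spans the kernel of $\chi_p$ on linear forms, and $\chi_p(w)\neq0$.

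Now $d_5(w^2u_{2\beta})$ is a multiple of $z\varphi$, and \eqref{DFive} shows that its image under $\chi_p$ is nonzero. Thus $\chi_p(\varphi)\neq0$ for every $p$. So $\varphi$ generates the invertible $\Lambda_0$-module $\pi_2T_4^4$. With \eqref{ETwo}, this gives the stated groups and the first family of $d_5$-differentials.

The class $d_5(w\varphi)$ is a $d_3$-cycle in $\pi_2T^8_8$, so it equals $cfz$ for some $c\in\Lambda_0$. The Leibniz rule gives $cfzw^2=d_5(w^3\varphi)=\varphi^2$. Applying each $\chi_p$ shows that $c$ is a unit. What remains after $d_5$ is $\Lambda_0[f^{\pm1},w^2]$. By Lemma~\ref{Nilp}, the class $f$ is hit by a differential of length at most $9$. Its source can only be a multiple of $w^2$, which gives $d_9$.

The last statement follows from Lemma~\ref{Cover} and Proposition~\ref{Key}.
\end{proof}

\begin{thebibliography}{DKLLW}

\bibitem[CPW]{CPW} J.~F. Carlson, C.~Peng, and W.~W. Wheeler, \emph{Transfer maps and virtual projectivity}, J. Algebra 204 (1998).

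\bibitem[D]{D} D.~Dugger, \emph{An Atiyah-Hirzebruch spectral sequence for $KR$-theory}, $K$-Theory 35 (2005).

\bibitem[DKLLW]{DKLLW} Z.~Duan, H.~J. Kong, G.~Li, Y.~Lu, and G.~Wang, \emph{$RO(G)$-graded homotopy fixed point spectral sequence for height $2$ Morava $E$-theory}, arXiv:2209.01830.

\bibitem[DLS]{DLS} Z.~Duan, G.~Li, and X.~D. Shi, \emph{Vanishing lines in chromatic homotopy theory}, arXiv:2204.08600.

\bibitem[GK]{GK} S.~Ghosh and A.~Kumar, \emph{Klein four slices of the representation suspensions of $H\mf{\F_2}$}, arXiv:2611.20547.

\bibitem[GKM]{GKM} B.~Guillou, J.~Keyes, and D.~Mehrle, \emph{The $RO(\mathcal K)$-graded homotopy of Klein-four normed Mackey functors}, arXiv:2507.12423.

\bibitem[GS]{GS} B.~Guillou and C.~Slone, \emph{The slices of quaternionic Eilenberg-Mac~Lane spectra}, Algebr. Geom. Topol. 25 (2025), 3341--3384.

\bibitem[GY]{GY} B.~Guillou and C.~Yarnall, \emph{The Klein four slices of $\SI^nH\mf\F_2$}, arXiv:1808.05547.

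\bibitem[HHR]{HHR} M.~A. Hill, M.~J. Hopkins, and D.~C. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016), 1--262.

\bibitem[HK]{HK} J.~Holler and I.~Kriz, \emph{On $RO(G)$-graded equivariant ``ordinary'' cohomology where $G$ is a power of $\Z/2$}, arXiv:1506.00997.

\bibitem[HS]{HS} J.~Hahn and X.~D. Shi, \emph{Real orientations of Lubin-Tate spectra}, arXiv:1707.03413.

\bibitem[HY]{HY} M.~A. Hill and C.~Yarnall, \emph{A new formulation of the equivariant slice filtration with applications to $C_p$-slices}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem[Kr]{Kr} S.~Kriz, \emph{Notes on equivariant homology with constant coefficients}, arXiv:2011.10622.

\bibitem[MSZ1]{MSZ1} L.~Meier, X.~D. Shi, and M.~Zeng, \emph{The localized slice spectral sequence, norms of Real bordism, and the Segal conjecture}, Adv. Math. 412 (2023), 108804.

\bibitem[MSZ2]{MSZ2} L.~Meier, X.~D. Shi, and M.~Zeng, \emph{A stratification of the equivariant slice filtration}, arXiv:2310.12105.

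\bibitem[S]{S} C.~Slone, \emph{Klein four $2$-slices and the slices of $\SI^{\pm n}H\ulZ$}, arXiv:2106.02767.

\bibitem[U]{U} J.~Ullman, \emph{On the regular slice spectral sequence}, Ph.D. thesis, MIT, 2013.

\bibitem[Wa]{Wa} R.~B. Warfield, Jr., \emph{A Krull-Schmidt theorem for infinite sums of modules}, Proc. Amer. Math. Soc. 22 (1969).

\bibitem[Wi]{Wi} D.~Wilson, \emph{On categories of slices}, arXiv:1711.03472.

\end{thebibliography}

\end{document}
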